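\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\calF{\mathcal{F}}
\def\calL{\mathcal{L}}
\def\calO{\mathcal{O}}
\def\frg{\mathfrak{g}}
\def\kbar{\overline{k}}
\def\bA{\mathbf{A}}
\def\bH{\mathbf{H}}
\def\bM{\mathbf{M}}
\def\be{\mathbf{e}}
\def\bw{\mathbf{w}}
\def\perf{\mathrm{perf}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Newton polygons and Viehweg hyperbolicity\\ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

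\begin{abstract}
A complex variety carrying a big local system with semisimple monodromy is of
log general type. We prove the analogous statement over a finite field, in every
dimension and every characteristic, for tame $\ell$-adic sheaves such that each
factor of the adjoint sheaf has a Frobenius slope less than $-1$ at some point.
Neither a lift to characteristic zero nor resolution of singularities is
assumed. The proof supplies versions in characteristic $p$ of the theorems of
Viehweg--Zuo and Campana--P\u{a}un. The first rests on a comparison of generic
and special Newton polygons, and on a bound for the symmetries of a formal
$F$-crystal.
\end{abstract}

Viehweg conjectured that the base of a maximally varying family of canonically
polarized complex manifolds is of log general type. This was proved in two steps.
Viehweg and Zuo \cite{VZ} found a big line bundle inside a tensor power of the
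logarithmic cotangent bundle, and Campana and P\u{a}un \cite{CP} showed that such
a line bundle forces the log canonical class to be big. The same conclusion holds
for a variety carrying a big local system with semisimple monodromy, by Zuo
\cite{Zuo} and Cadorel, Deng and Yamanoi \cite{CDY}. (Big means that the
monodromy stays infinite on every subvariety of positive dimension through a very
general point.)

In characteristic $p$, Moret-Bailly's pencil of abelian surfaces \cite{MB}
suggests measuring variation by monodromy rather than by moduli. The closest
earlier result is due to Baudin, Patakfalvi and Zhang \cite{BPZ}, following
Esnault and Shiho \cite{ES} and Tsuzuki \cite{Tsu1}. They show that
$F$-isocrystals on a smooth projective variety have constant Newton polygon if
$\mu_{\max}(\Omega^1) \leq 0$ for an ample polarization, and they deduce
isotriviality theorems. To prove that a variety is of general type, one must also
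treat the classes on the boundary of the movable cone, and produce a fibration
from such a class. The second step presents a similar obstacle: the semipositivity
theorems of \cite{Lan} use intersections of nef divisors, and give
semistability only for large $p$ (see also \cite[Remark~1.7]{BPZ}).

Here we carry out both steps. Let $X$ be a smooth projective variety over a finite
field, $\Delta$ a simple normal crossings divisor, and $\calL$ a tame, big,
geometrically semisimple $\ell$-adic sheaf on $X \setminus \Delta$. Suppose that
each irreducible factor of the adjoint sheaf of $\calL$ has a Frobenius slope less
than $-1$ at one closed point. Our main result (Theorem~\ref{thm:main}) is that
$K_X + \Delta$ is then big. For a family of threefolds with full symplectic
monodromy on $H^3$, the slope condition asks only for one fibre with a slope less
than $1$. The analogue of the Campana--P\u{a}un theorem (Theorem~\ref{thm:cp})
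requires no condition on slopes. We do not settle the case of factors whose
adjoint slopes all lie in $[-1,1]$, such as those coming from abelian varieties.

The first step runs as follows. Suppose the logarithmic cotangent bundle is
nonpositive with respect to a movable class $\alpha$. Then the generic and special
Newton polygons of an overconvergent $F$-isocrystal, in the sense of Kedlaya
\cite{Ked1}, agree along every divisor of positive $\alpha$-degree. It follows
that the formal germ of the crystal is constant along a fibration determined by
$\alpha$, so the monodromy along the fibres acts on that germ. But an infinite
group of automorphisms of a germ yields a horizontal section whose coefficients
grow at most linearly, and a slope less than $-1$ rules this out.

\section{Notations}

The following notations are fixed throughout.

\begin{list}{}{\setlength{\itemsep}{0pt}\setlength{\parsep}{0pt}
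\setlength{\labelwidth}{0.75in}\setlength{\leftmargin}{1in}
\setlength{\labelsep}{0.25in}}
\item[$k$] A perfect field of characteristic $p>0$, with algebraic closure $\kbar$
\item[$X$] A smooth geometrically connected $k$-variety of dimension $n \geq 1$
\item[$\Delta$] A simple normal crossings divisor on $X$, with complement $X^\circ$
\item[$\Omega$] The sheaf $\Omega^1(\log \Delta)$ on $X_{\kbar}$
\item[$K$] The function field of $X_{\kbar}$
\item[$\kappa$] An algebraic closure of $K$
\item[$y$] The resulting $\kappa$-point of $X^\circ$
\item[$G(\kappa_1)$] The group $\Aut(\kappa/K\kappa_1)$, for an algebraically closed
field $\kappa_1$ with $\kbar \subseteq \kappa_1 \subseteq \kappa$
\item[$R$] The ring $W(\kappa)[[x_1, \dots, x_n]]$
\item[$(x)$] The ideal generated by $x_1, \dots, x_n$
\item[$|\cdot|$] The $p$-adic absolute value, with $|p| = p^{-1}$
\item[$|f|_m$] The largest absolute value of a coefficient of degree at most $m$
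in a power series $f$, or in a matrix of such series
\end{list}

If $\kappa_1 \neq \kappa$, then $K\kappa_1$ is the function field of a subvariety
of $X^\circ_{\kappa_1}$ of positive dimension which dominates $X$. We call a
continuous representation or quotient of $G(\kbar)$ \emph{big} if $G(\kappa_1)$ has
infinite image for every $\kappa_1 \neq \kappa$.

Unless coefficients are mentioned, $F$-isocrystals are $\QQ_p$-linear, and their
Frobenius $\varphi$ covers the absolute Frobenius. An overconvergent
$F$-isocrystal on $X^\circ$ is \emph{docile} if it has unipotent monodromy along
$\Delta$. It then extends to a locally free convergent log $F$-isocrystal on
$(X, \Delta)$ with nilpotent residues, compatibly with tensor products and exact
sequences \cite[Theorem~6.4.5]{Ked2}. We use the basic theory of slopes
\cite{Katz1} freely, as well as the following theorem of D'Addezio. (For curves,
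see also Tsuzuki \cite{Tsu2}.)

\begin{theorem} \label{thm:hull}
Let $E$ be an irreducible overconvergent $F$-isocrystal on $X^\circ$, and restrict
it to a dense open set on which its Newton polygon is constant. Then every nonzero
convergent sub-$F$-isocrystal contains the step of least slope of the slope
filtration.
\end{theorem}

This is the theorem on $\dagger$-hulls in \cite{DA2}. It applies because $E$ remains
irreducible as an overconvergent object on the open set
\cite[Proposition~5.3.1]{Ked2}.

\section{Slopes with respect to a weight}

We will pass repeatedly to inseparable quotients of $X$, whose singularities we
cannot control. For this reason we set up slope theory using only divisorial
valuations.

A \emph{weight} is a nonzero function $\alpha$ from the prime divisors of
$X_{\kbar}$ to $\RR_{\geq 0}$ such that $\sum_D \alpha(D) \ord_D(f) = 0$ for all
$f \in K^\times$. If $X$ is projective, every nonzero linear form on
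$N^1(X_{\kbar})_\RR$ which is nonnegative on effective divisors is a weight. Fix a
weight $\alpha$. A \emph{place} is a valuation $v$ of $\kappa$ extending $\ord_D$
for some $D$ with $\alpha(D) > 0$. It is \emph{logarithmic} if
$D \subseteq \Delta_{\kbar}$. Write $\calO_v$ for its valuation ring, and put
\[
\kappa_0 = \bigcap_v \calO_v.
\]
By the product formula, a nonzero element of $\kappa_0$ is a unit at every place.
Hence $\kappa_0$ is an algebraically closed field, and
$\kbar \subseteq \kappa_0 \neq \kappa$.

A \emph{bundle} is a finite dimensional $\kappa$-vector space with an
$\calO_v$-lattice for each place. We require these data to be defined over a finite
extension of $K$, and one basis to generate the lattices above all but finitely
many $D$. A morphism is a linear map respecting the lattices. Subspaces and
quotients receive the induced lattices. To define $\deg E$, take a nonzero element
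of $\det E$, average its valuations over the places above $D$ (of a sufficiently
large finite normal extension of $K$), multiply by $\alpha(D)$ and sum over $D$.
The slope of $E$ is its degree divided by its rank. A vector bundle on $X_{\kbar}$
defines a bundle, of degree $\alpha(c_1)$. The Frobenius pullback $F^*$ multiplies
degrees by $p$.

These are adelic vector bundles in the sense of Chen and Moriwaki. Each has a
Harder--Narasimhan filtration over $\kappa$ \cite[Chapter~4]{CM1}, and hence slopes
$\mu_{\max} = s_1 \geq s_2 \geq \cdots \geq \mu_{\min}$, counted with multiplicity.
By uniqueness, if $E$ is defined over $L$, then the filtration is defined over
$L^{\perf}$. The \emph{gap} of a step of rank $r$ is $s_r - s_{r+1}$. In an
extension, the sum of the $i$ largest slopes is at most the corresponding sum for
the split extension. Finally,
\begin{equation} \label{eq:tensor}
\mu_{\max}(E \otimes E') \leq \mu_{\max}(E) + \mu_{\max}(E'),
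\end{equation}
and dually for $\mu_{\min}$. This is the theorem of Ramanan and Ramanathan
\cite{RR}, in the form proved in \cite[Chapter~3]{CM2} for perfect fields with a
product formula. There is no error term, as no place is archimedean.

\begin{lemma} \label{lem:poly}
If $\mu_{\max}(E) \leq 0$, the same is true of the bundle associated to $E$ by any
polynomial representation of the general linear group over $\kbar$.
\end{lemma}
\begin{proof}
By \eqref{eq:tensor} and the Harder--Narasimhan filtration, we may assume that $E$
is semistable, of slope $s \leq 0$, and that the representation is irreducible, of
degree $a$. It is then a subquotient of the $a$-th tensor power. The bundle
$E^{\otimes a}$ is semistable, and every subquotient representation gives a bundle
of the same slope $as$. All these bundles are therefore semistable.
\end{proof}

A \emph{model} is a field $L$ with $K^{p^e} \subseteq L \subseteq K$ for some $e$.
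The derivations of $L$ form a bundle $T_L$ of rank $n$. Its lattice at $v$ consists
of the derivations preserving $\calO_v \cap L$ and, if $v$ is logarithmic, also its
maximal ideal. Thus $T_K$ is dual to $\Omega$. A \emph{foliation} is an
$L$-subspace of $T_L$ closed under brackets and $p$-th powers. By Jacobson's
correspondence, the kernel $L'$ of a foliation of rank $r$ is a model with
$L^p \subseteq L'$ and $[L:L'] = p^r$. The next lemma is a logarithmic form of a
sequence of Ekedahl \cite{Eke}.

\begin{lemma} \label{lem:quot}
For a foliation $\calF \subseteq T_L$ with kernel $L'$, there is a sequence of
bundles, exact on all lattices,
\[
0 \to T_L/\calF \to T_{L'} \to F^* \calF \to 0.
\]
\end{lemma}
\begin{proof}
The maps are given by restricting derivations along
$L^p \subseteq L' \subseteq L$. Fix a place. The residue field of $L$ has
transcendence degree $n-1$ over $\kbar$, so $L/L^p$ has no defect. We can therefore
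choose a $p$-basis $t_1, \dots, t_n$ of $L$, consisting of a uniformizer and lifts of
a $p$-basis of the residue field, with $t_{r+1}, \dots, t_n \in L'$. Then
$t_1^p, \dots, t_r^p, t_{r+1}, \dots, t_n$ is a $p$-basis of the same kind for $L'$.
In both fields the lattice of derivations is generated by the partial derivatives,
where at a logarithmic place we use $t\, \partial/\partial t$ for the uniformizer $t$.
The first $r$ generators for $L$ span $\calF$, and exactness can be read off.
\end{proof}

We have two sources of foliations. The second uses the canonical connection, as in
Mehta and Ramanathan \cite{MR}.

\begin{lemma} \label{lem:gap}
Let $L$ be a model.
\begin{enumerate}
\item[(a)] A Harder--Narasimhan step of $T_L$ which is defined over $L$ and has
positive slopes is a foliation.
\item[(b)] Let $E$ be a bundle defined over $L$. If some Harder--Narasimhan step $E'$,
with gap $\delta$, is not defined over $L$, then there is a foliation
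$\calF \neq T_L$ with $\mu_{\max}(T_L/\calF) \leq -p\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Call the step $\calF$. The bracket gives a morphism
$\calF \otimes \calF \to T_L/\calF$, which vanishes because
$2\mu_{\min}(\calF) > \mu_{\max}(T_L/\calF)$. The $p$-th power then gives a morphism
$F^*\calF \to T_L/\calF$, which vanishes for the same reason.

(b) Let $e \geq 1$ be minimal such that $F^{e*}E'$ is defined over $L$. The bundle
$F^{e*}E$ has a canonical flat connection with zero $p$-curvature, which respects
the lattices. The derivations preserving $F^{e*}E'$ thus form a foliation $\calF$.
By Cartier descent and the minimality of $e$, we have $\calF \neq T_L$. The
connection gives an injective morphism from $T_L/\calF$ to
$F^{e*}\Hom(E', E/E')$, whose slopes are at most $-p^e\delta$.
\end{proof}

\section{Positive foliations and the fundamental group}

The goal of this section is the analogue of the theorem of Campana and P\u{a}un. We
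first build an infinite tower of increasingly positive foliations, and then show
that its leaves are algebraic with finite monodromy.

\begin{prop} \label{prop:tower}
Suppose $\deg T_K \geq 0$ and $\mu_{\max}(T_K) > 0$. Then there exist $c>0$ and
models $L_0 \supset L_1 \supset \cdots$ such that $L_{j+1}$ is the kernel of a
nonzero foliation $\calF_j \subseteq T_{L_j}$ with $\mu_{\min}(\calF_j) \geq cp^j$.
\end{prop}
\begin{proof}
Let $P(E)$ be the sum of the positive slopes of $E$, which is the largest degree of
a subspace. Put $N(E) = P(E) - \deg E$. Both $P$ and $N$ are subadditive in
extensions.

We first find a model $L_0$ with $\deg T_{L_0} > n^2 N(T_{L_0})$. If $N(T_K) = 0$,
take $L_0 = K$. Otherwise, suppose $T = T_L$ has $\deg T \geq 0$ and $N = N(T) > 0$.
Then $s_1 \geq N/n$ and $s_n < 0$. Hence some Harder--Narasimhan step has positive
slopes and gap at least $N/n^2$. If this step is defined over $L$, it is a
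foliation, and by Lemma~\ref{lem:quot} its kernel $L'$ satisfies
\[
\deg T_{L'} \geq \deg T + N/n, \qquad N(T_{L'}) \leq N.
\]
If not, let $\calF$ be the foliation of Lemma~\ref{lem:gap}(b), with kernel $L'$,
and put $Q = T/\calF$. Then $P(Q) = 0$ and $P(\calF) \leq P(T)$, so
$N(Q) + N(\calF) \leq N$. Also $\deg Q \leq -pN/n^2$. Therefore
\[
\deg T_{L'} = p \deg T - (p-1)\deg Q \geq p(\deg T + N/n^2), \qquad
N(T_{L'}) \leq pN.
\]
In both cases $\deg T_{L'} > 0$, and the ratio $\deg/N$ becomes infinite or
increases by at least $1/n^2$. Finitely many such steps lead to $L_0$.

Choose $m>0$ with $\mu_{\min}(T_{L_0}) \geq -m$ and $\deg T_{L_0} > n^2 m$. Suppose
$L_j$ satisfies the same two inequalities, and let $s_1 \geq \cdots \geq s_n$ be the
slopes of $T_{L_j}$. Let $r = r_j$ be the largest index such that $s_r > m$ and
either $r = n$ or $s_r - s_{r+1} > m$. Such an index exists because $s_1 > nm$, and
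every slope after $s_r$ is at most $nm$. By Lemma~\ref{lem:gap}, the step $\calF_j$
of rank $r$ is defined over $L_j$ and is a foliation. Let $L_{j+1}$ be its kernel.
Write $B_i(j)$ for the sum of the $i$ smallest slopes of $T_{L_j}$. By
Lemma~\ref{lem:quot}, $B_i(j+1)$ is at least the sum of the last $i$ terms of
\begin{equation} \label{eq:list}
ps_1, \dots, ps_r, s_{r+1}, \dots, s_n.
\end{equation}
Thus each $B_i(j)$ is nondecreasing in $j$, and the construction continues.

We have $B_n(j) \to \infty$. Let $i \geq 0$ be the largest index for which $B_i(j)$
is bounded, and put $u_j = B_{i+1}(j) - B_i(j)$. Then $u_j \to \infty$, so
$r_j \geq n-i$ for large $j$. Whenever $r_j > n-i$, the sum $B_i$ increases by at
least $(p-1)m$, so this happens only finitely often. For large $j$ we conclude that
$\mu_{\min}(\calF_j) = u_j$, and \eqref{eq:list} gives $u_{j+1} \geq pu_j - O(1)$.
Since $u_j \to \infty$, the required bound follows.
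\end{proof}

Let $\Pi$ be the Galois group of the largest separable extension of $K$ which is
tame at the logarithmic places and unramified at the other places. The next proof
adapts the algebraicity criteria of Bost \cite{Bost} and Bogomolov--McQuillan
\cite{BM}, with the bound made uniform over covers in the manner of Nori
\cite{Nori}.

\begin{prop} \label{prop:finite}
Suppose $\deg T_K \geq 0$ and $\mu_{\max}(T_K) > 0$. Then $\Pi$ is not big.
\end{prop}
\begin{proof}
Take the tower of Proposition~\ref{prop:tower}. Put $L_\infty = \bigcap_j L_j$, and
let $z_1, \dots, z_d$ be a transcendence basis of $L_0$ over $L_\infty$. Since $L_j$
contains $L_\infty$ and $L_0^{p^j}$, we have $[L_0:L_j] \leq Cp^{jd}$ for a constant
$C$. In particular $d \geq 1$.

A finite quotient of $\Pi$ defines compatible Galois extensions $\tilde L_j/L_j$.
The field $\tilde L_\infty = \bigcap_j \tilde L_j$ is algebraic over $L_\infty$, which
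is its field of Galois invariants. The foliation $\calF_j$ extends to $\tilde L_j$,
with kernel $\tilde L_{j+1}$. By the condition on ramification, its lattices preserve
the valuation rings of $\tilde L_j$.

Let $V \subset \tilde L_0$ be a finite dimensional $\kbar$-subspace containing $1$.
Let $V_j$ be its span over $\tilde L_j$, of dimension $d_j$. We make $V_j$ a bundle
using the lattices generated by $V$, so that $\deg V_j \geq 0$. Choose $h>0$ with
$\deg V_0 \leq h$.

Put $N_0 = V_{j+1} \otimes_{\tilde L_{j+1}} \tilde L_j$, on which $\calF_j$ acts
through the second factor. Let $N_1$ be the kernel of the surjection $N_0 \to V_j$.
For $a \geq 1$, let $N_{a+1}$ consist of those $w \in N_a$ with
$\calF_j w \subseteq N_a$. The intersection of the $N_a$ is stable under $\calF_j$,
so it descends to a subspace of $V_{j+1}$. This subspace maps to zero in
$\tilde L_0$, so it vanishes. Differentiation gives injective morphisms
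\[
N_a/N_{a+1} \to (N_{a-1}/N_a) \otimes \calF_j^\vee \qquad (a \geq 1).
\]
By \eqref{eq:tensor} and induction, $\mu_{\max}(V_j) \leq h$ for all $j$, and
$\mu_{\max}(N_1) \leq h - cp^j$.

Now choose $j$ with $cp^j \geq 2h$. For $j' \geq j$, the kernel of the morphism of
bundles $V_{j'} \to V_j$ has slopes at most $-h$. Hence
\[
0 \leq \deg V_{j'} \leq h d_j - h(d_{j'} - d_j),
\]
and so $d_{j'} \leq 2d_j \leq 2Cp^{jd}$. Once the $d_{j'}$ have stabilized, a fixed
subset of $V$ is a basis of every $V_{j'}$. The coordinates of an element of $V$ in
this basis lie in every $\tilde L_{j'}$. Thus the span of $V$ over $\tilde L_\infty$
has dimension at most $2Cp^{jd}$.

Let $b_1 = 1, \dots, b_e$ be a basis of $\tilde L_0$ over $L_0 \tilde L_\infty$. Take
for $V$ the span of the products $b_i z_1^{a_1} \cdots z_d^{a_d}$ with
$0 \leq a_1, \dots, a_d < t$. These $et^d$ elements are independent over
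$\tilde L_\infty$. We may take $h = th_0 + h_1$, where $h_0 > 0$ depends only on the
$z_i$ and $h_1$ is independent of $t$. Choosing $j$ minimal and letting
$t \to \infty$, we get
\[
e \leq 2C(2ph_0/c)^d.
\]
This bound does not depend on the quotient of $\Pi$. If $\kappa_1$ is the algebraic
closure of $L_\infty$, then $\kappa_1 \neq \kappa$, and the image of $G(\kappa_1)$ in
our quotient has order at most $e$. Its image in $\Pi$ is therefore finite.
\end{proof}

\begin{theorem} \label{thm:cp}
Suppose $X$ is projective and the fundamental group of $X^\circ_{\kbar}$, tame along
$\Delta$, is big. Then $K_X + \Delta$ is pseudoeffective. If some tensor power of
$\Omega$ has a big invertible subsheaf, then $K_X + \Delta$ is big.
\end{theorem}
\begin{proof}
Let $\alpha$ be a nonzero linear form on $N^1(X_{\kbar})_\RR$, nonnegative on
effective divisors, with $\alpha(K_X+\Delta) \leq 0$. Such a form exists unless
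$K_X + \Delta$ is big. The tame fundamental group is a quotient of $\Pi$, so
Proposition~\ref{prop:finite} shows that all slopes of $\Omega$ are zero. In
particular $\alpha(K_X+\Delta) = 0$, which proves the first claim. By
\eqref{eq:tensor}, every invertible subsheaf of a tensor power of $\Omega$ has
nonpositive degree. As $\alpha$ is positive on big classes, the second claim
follows.
\end{proof}

\section{Two estimates for horizontal sections}

The local input to the main theorem consists of a lower bound for the growth of
horizontal sections, coming from Frobenius, and an upper bound, coming from a
symmetry.

Identify $R/pR$ with the completed local ring of $X_\kappa$ at $y$. An
$F$-isocrystal $E$ on $X^\circ$ gives a free $R[1/p]$-module with connection, whose
fibre at $x=0$ is $E_y$. Each element of $E_y$ extends uniquely to a horizontal
section $\bw$ over $W(\kappa)[1/p][[x]]$. A change of basis over $R[1/p]$ alters
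$|\bw|_m$ by a factor bounded independently of $m$.

The first estimate belongs to Dwork's theory of logarithmic growth; compare
Chiarellotto and Tsuzuki \cite{CT}. The passage from $X$ to its completion follows
an idea of D'Addezio and van Hoften \cite{DvH}.

\begin{lemma} \label{lem:lower}
Let $E$ be an irreducible overconvergent $F$-isocrystal on $X^\circ$, with least
generic slope $\lambda_0$. Let $\bw$ be a nonzero horizontal section such that
$\varphi^s \bw(0) = p^{s\lambda} \bw(0)$, for some $s \geq 1$ and
$\lambda > \lambda_0$. Then there exists $c>0$ such that
$|\bw|_m \geq c\, m^{\lambda - \lambda_0}$ for all large $m$.
\end{lemma}
\begin{proof}
We evaluate $E$ on a ring $S$ with coordinates $t_i$ and Frobenius lift
$\sigma(t_i) = t_i^p$, in three situations.
\begin{enumerate}
\item[(i)] $S$ is a $p$-adically complete smooth lift of a small affine open subset
of $X^\circ$, on which the Newton polygon is constant.
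\item[(ii)] $S = R$, with coordinates induced from (i) by a lift of the natural map.
\item[(iii)] $S = R$, with $t_i = x_i$.
\end{enumerate}
In each case, $\tilde S = W((S/pS)^{\perf})$ is the $p$-adic completion of the free
$S$-module on the monomials $t^a$, for $a \in (\ZZ[1/p] \cap [0,1))^n$. Let $E_0$ be
the subobject of slope $\lambda_0$. The slope filtration splits uniquely over
$\tilde S[1/p]$, which gives a Frobenius equivariant projection
\[
\pi = \sum_a t^a \pi_a \colon E \to E_0 \otimes_S \tilde S.
\]
Put $N_0 = \bigcap_a \ker \pi_a$. Let $N_{i+1}$ be the kernel of the linear map
$N_i \to (E/N_i) \otimes \Omega^1_S$ induced by the connection. All these
submodules are saturated. Hence finitely many $\pi_a$ suffice to define $N_0$, and
the $N_i$ stabilize at the largest submodule $N$ of $N_0$ stable under the
connection. The span of $\varphi(N)$ is also such a submodule, so $N$ is stable
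under $\varphi$. Thus $N$ is the largest sub-$F$-isocrystal of $E$ in which the
slope $\lambda_0$ does not occur.

In (i), $N = 0$ by Theorem~\ref{thm:hull}. The formation of the $\pi_a$ and $N_i$
commutes with the flat base change from (i) to (ii), so $N=0$ in (ii). The last
description of $N$ does not involve the Frobenius lift, so $N = 0$ in (iii) as well.

We now work in (iii). If every $\pi_a(\bw)$ vanished, then $\bw$, being horizontal,
would lie in the extension of every $N_i$ to the flat $R[1/p]$-algebra
$W(\kappa)[1/p][[x]]$. Hence $\pi(\bw) \neq 0$. After replacing $s$ by a multiple, we
can choose a basis of $E_0$ over $R[1/p]$ on which $\varphi^s$ acts by
$p^{s\lambda_0}$. Some coordinate of $\pi(\bw)$ is then a nonzero series
\[
f = \sum_{a \in \ZZ[1/p]_{\geq 0}^n} c_a x^a, \qquad
\sigma^s(f) = p^{s(\lambda - \lambda_0)} f.
\]
This equation forces $c_0 = 0$ and
$|c_{p^{sj}a}| = p^{sj(\lambda-\lambda_0)} |c_a|$. Since $\pi$ has bounded
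coefficients, $|f|_m$ is at most a constant times $|\bw|_m$, and the lemma follows.
\end{proof}

Let $\Gamma$ be an $r \times r$ matrix of $1$-forms over $R$, relative to
$W(\kappa)$. For a substitution $x \mapsto \gamma(x)$ with $\gamma(0) = 0$ and a
matrix $H \in \GL_r(R)$, put
\[
\Gamma \cdot (\gamma, H) = H^{-1} \gamma^*(\Gamma) H + H^{-1} dH.
\]
This is a right action of the monoid of such pairs. The second estimate uses the
growth of ramification of the $p$-power iterates of an automorphism, familiar from
Sen \cite{Sen}.

\begin{lemma} \label{lem:upper}
Suppose $dU + \Gamma U = 0$ and $U(0) = 1$, with $U$ a matrix over
$W(\kappa)[1/p][[x]]$. Suppose $\Gamma \cdot (\gamma, H) = \Gamma$, where both the
linear part of $\gamma$ and the matrix $g = H(0)^{-1}$ are congruent to $1$ modulo
$p$. Then
\[
|U (\log g) U^{-1}|_m \leq pm \qquad (m \geq 1).
\]
\end{lemma}
\begin{proof}
Let $h$ be the operator $w \mapsto H^{-1} \gamma^* w$ on column vectors. It preserves
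horizontal sections, so $h(U) = Ug$. Modulo $p$, the operators $h-1$ and
$\gamma^*-1$ raise the $(x)$-adic order, and $h^q - 1 = (h-1)^q$ for every power $q$
of $p$; likewise for $\gamma^*$. Thus if we write $h^q(w) = H_q\, w(x+\delta)$, then
$\delta \in (x)$, and $H_q - 1$ and $\delta$ are divisible by $p$ in $R/(x)^q$.

The differential equation gives $\partial^a U = G_a U$ with $G_a$ a matrix over $R$.
By Taylor's formula,
\[
U g^q U^{-1} = H_q \sum_a \frac{\delta^a}{a!} G_a,
\]
where the sum is finite modulo $(x)^q$. For a nonzero multi-index $a$, the number
$p^{a_1 + \cdots + a_n}/a!$ lies in $p\ZZ_p$. Modulo $(x)^q$, the matrix $Ug^qU^{-1}$
is therefore integral and congruent to $1$ modulo $p$. Its logarithm
$qU(\log g)U^{-1}$ is then integral modulo $(x)^q$. Take $q$ minimal with $q > m$.
\end{proof}

\section{Generic and special Newton polygons}

In this section $E$ is a docile $F$-isocrystal of rank $r$ on $X^\circ_{\kbar}$. We
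show that if $\mu_{\max}(\Omega) \leq 0$, then its Newton polygon does not jump at
any place.

Choose a lattice $M$ in $E$ at the generic point, stable under the connection, so
that $M$ is a crystal on $\operatorname{Spec} K$. We can arrange that $M_y$ has a
basis $\be_1, \dots, \be_r$ with $\varphi^s \be_i = p^{s\lambda_i} \be_i$, for a
suitable $s$. Indeed, over a Cohen ring of $K$, the graded piece of slope $\lambda$
of the slope filtration has a lattice which is a unit-root crystal for
$p^{-s\lambda}\varphi^s$. Lift bases of these lattices to $E$, and multiply them by
powers of $p$ which increase rapidly with $\lambda$. This makes the off-diagonal
blocks of the connection integral, along with those of the splitting of the slope
filtration over $W(K^{\perf})[1/p]$. We call $\be = (\be_i)$ the \emph{frame}.

A \emph{chart} at a prime divisor $D$ consists of the following data.
\begin{enumerate}
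\item A $p$-adically complete smooth lift $S$ of an affine open set which meets $D$
and meets no other component of $\Delta_{\kbar}$.
\item \'Etale coordinates $t_1, \dots, t_n$, with $t_1$ cutting out $D$ if
$D \subseteq \Delta_{\kbar}$. We put $\sigma(t_i) = t_i^p$.
\item A basis of the $S$-module of those sections of the log extension of $E$ over
$S[1/p]$ which lie in $M$ at the generic point.
\end{enumerate}
The module in 3 is reflexive, so it is free near the generic point of $D$. Charts
thus exist, even with $t_1$ cutting out $D$, and a single chart serves for all but
finitely many $D$. The bases in 3 make $\overline{M} = M_y/pM_y$ into a bundle.

If $t_1$ cuts out $D$, the \emph{special Newton polygon} at $D$ is the Newton polygon
of $\varphi$ modulo $t_1$, at the generic point of $D$. For a boundary point of a
curve, this is the special Newton polygon of \cite{Ked1}. By Grothendieck's theorem,
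it lies on or above the generic polygon and has the same endpoints.

Given a chart, define $\iota \colon S \to S[[x]]$ by $\iota(t_i) = t_i + x_i$, except
that $\iota(t_1) = t_1(1+x_1)$ if $D \subseteq \Delta_{\kbar}$. Pulling back along
$\iota$ gives a connection matrix $\Gamma$ over $S[[x]]$, relative to $S$. Let $U$ be
the matrix over $S[1/p][[x]]$ with $dU + \Gamma U = 0$ and $U(0)=1$.

The Frobenius equivariant embedding $S \to W(\kappa)$ is isometric, and it lands in
$W(\calO_v)$ for every place $v$ above $D$. Through it, $\Gamma$ describes the crystal
$M$ on the formal neighborhood of $y$, in coordinates whose differentials generate
the lattice of $\Omega$ at $v$. Since $M$ is a crystal, the matrices attached to any
two charts are related by
\begin{equation} \label{eq:change}
\Gamma' = \Gamma \cdot (\gamma, H), \qquad U' = H^{-1} \gamma^*(U) H(0).
\end{equation}
Here $\gamma$ lifts the change of coordinates, and $H(0)$ is the change of basis in
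$M_y$.

\begin{prop} \label{prop:newton}
Suppose $\mu_{\max}(\Omega) \leq 0$ and $\alpha(D) > 0$. Then the special Newton
polygon of $E$ at $D$ equals the generic Newton polygon.
\end{prop}
\begin{proof}
Suppose not. Then for some exterior power of $E$, the largest special slope is less
than the largest generic slope. The same holds for an irreducible subquotient
containing that generic slope. We may thus assume that $E$ is irreducible, with
generic slopes ranging from $\lambda_0$ to $\lambda_1$, and with largest special slope
$\lambda' < \lambda_1$. Note that $\lambda_0 \leq \lambda'$.

Write $|U|_m = p^{b(m)}$. By \eqref{eq:change}, the integer $b(m)$ is independent of
the chart. By Lemma~\ref{lem:lower},
\begin{equation} \label{eq:b}
b(m) \geq (\lambda_1 - \lambda_0) \log_p m - O(1).
\end{equation}
In particular, $b(m) > b(m-1)$ for infinitely many $m$. For such $m$, the reduction
of $p^{b(m)}U$ modulo $(x)^{m+1}$ and $p$ is a nonzero matrix of forms of degree $m$.
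By \eqref{eq:change}, it defines an element
\[
\psi_m \in \End(\overline{M}) \otimes \Sym^m \Omega
\]
which is independent of the chart, and hence integral at every place. By
\eqref{eq:tensor} and Lemma~\ref{lem:poly}, the line spanned by $\psi_m$ has degree at
most $\mu_{\max}(\End \overline{M})$. The order of vanishing of $\psi_m$ along $D$ is
therefore bounded independently of $m$.

Now take a chart in which $t_1$ cuts out $D$, and extend $\sigma$ to $S[[x]]$ by
$\sigma(x_i) = x_i^p$. The pullback of $E$ along $\iota$ has a Frobenius for this lift.
Let $A_j \in \GL_r(S[[x]][1/p])$ be the matrix of its $j$-th power. Frobenius preserves
horizontal sections, so $A_j \sigma^j(U) = U A_j(0)$. Therefore
\[
U \equiv A_j A_j(0)^{-1} \pmod{(x)^{p^j}}.
\]
At the generic point of $(S/pS)[[x]]$, the slopes are the generic slopes of $E$. By
the Dieudonn\'e--Manin theorem, $A_j$ has $p$-adic norm $O(p^{-j\lambda_0})$.
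Similarly, $A_j(0)^{-1}$ has norm $O(p^{j\lambda'})$ modulo $t_1$.

Fix $e \geq 0$. We have $A_j(0)^{-1} = \sigma^e(A_{j-e}(0)^{-1}) A_e(0)^{-1}$, so the
last bound also holds modulo $t_1^{p^e}$, with a constant depending on $e$. Modulo
$t_1^{p^e}$, the coefficients of $U$ of degree at most $m$ thus have norm
$O(m^{\lambda' - \lambda_0})$. Comparing with \eqref{eq:b}, we see that $\psi_m$ vanishes
to order at least $p^e$ along $D$ for large $m$. Since $e$ is arbitrary, this is a
contradiction.
\end{proof}

\begin{cor} \label{cor:frame}
Suppose $\mu_{\max}(\Omega) \leq 0$, and let $v$ be a place above $D$. Then the matrix
of the frame in the basis of a chart at $D$ lies in $\GL_r(W(\calO_v))$.
\end{cor}
\begin{proof}
Let $M_v \subset M_y$ be the span over $W(\calO_v)$ of the basis of the chart. Let
$\lambda$ be the least slope and $d$ its multiplicity. The operator
$u = p^{-s\lambda}\varphi^s$ preserves $M_v[1/p]$ and $M_y$, hence $M_v$. Fix
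$a \geq 1$. For large $j$, the minors of size $d+1$ of the matrix of $u^j$ vanish
modulo $p^a$, as we see from the frame. By Proposition~\ref{prop:newton}, some minor of
size $d$ is a unit. The same holds for $u^{2j}$, so $M_v/p^aM_v$ is the direct sum of
the image and the kernel of $u^j$.

In the limit, $M_v$ is the sum of a summand on which $u$ is bijective and a summand on
which it is topologically nilpotent. As $\calO_v$ is strictly henselian, the first
summand has a basis fixed by $u$. It is therefore generated by the $\be_i$ of slope
$\lambda$. The second summand spans the same $W(\kappa)$-module as the remaining
$\be_i$, and we repeat the argument with it.
\end{proof}

\section{Construction of symmetries}

We now show that the monodromy of $G(\kappa_0)$ acts on the formal germ of the crystal
at $y$. This resembles Chai's local stabilizer principle \cite{Chai}, with
nonpositivity of $\Omega$ in the role of Hecke symmetry.

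The group $G(\kbar)$ acts semilinearly on $M_y$, commuting with $\varphi$. Writing
$\tau(\be) = \be\, \rho(\tau)$, we obtain a representation
\[
\rho \colon G(\kbar) \to \GL_r(W(\FF_{p^s})).
\]
It is the sum of the $p$-adic representations attached to the graded pieces of the
slope filtration. In particular, it is unramified on the open subset of
$X^\circ_{\kbar}$ where the Newton polygon is generic.

\begin{theorem} \label{thm:rho}
Suppose $\mu_{\max}(\Omega) \leq 0$. Let $E$ be a docile $F$-isocrystal on $X^\circ$,
with a bracket $E \otimes E \to E$ making $E_y$ a semisimple Lie algebra. Suppose $E$
is a direct sum of irreducible $F$-isocrystals, each having a generic slope less than
$-1$. Then $\rho(G(\kappa_0))$ is finite.
\end{theorem}
\begin{proof}
Choose a chart for each $D$, using one chart for all but finitely many $D$. In each
chart, conjugate the connection matrix by the matrix of the frame. Call the result
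$\Gamma_D$, or simply $\Gamma$ for the common chart. By Corollary~\ref{cor:frame},
$\Gamma_D$ has coefficients in $W(\calO_v)$ for every place $v$ above $D$. By
\eqref{eq:change}, $\Gamma_D = \Gamma \cdot h_D$ for a pair $h_D = (\gamma, H)$ with
$H(0) = 1$, and we may take $h_D = 1$ for all but finitely many $D$. Before
conjugation, the connection matrix had coefficients in $W(K^{\perf})$. Hence
\begin{equation} \label{eq:galois}
\tau(\Gamma) = \rho(\tau)^{-1} \Gamma \rho(\tau) \qquad (\tau \in G(\kbar)).
\end{equation}

Fix a level $N \geq 1$. Using Witt coordinates, the matrices of $1$-forms modulo $p^N$
and $(x)^N$ form an affine space $\bA$ over $\FF_p$. The pairs $(\gamma, H)$ modulo
$p^N$ and $(x)^{N+1}$, with $\gamma(0) = 0$ and $H(0)=1$, form an algebraic monoid $\bM$
acting on $\bA$. Its group of units $\bH$ is open and dense. Taking the linear part of
$\gamma$ modulo $p$ gives a surjection $\bH \to \GL_n$ with unipotent kernel.

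We claim that the closure of the orbit $\Gamma \bH$ in $\bA$ is defined over
$\kappa_0$. Let $P$ be the space of polynomials on $\bA$ over $\kbar$ of degree at most
some bound. For $f \in P$, let $f_\Gamma$ be the function $m \mapsto f(\Gamma m)$ on
$\bM$. There is a finite dimensional $\kbar$-space $Q$ of functions on $\bM$, stable
under left translation, such that $f_\Gamma \in Q \otimes \kappa$ for all $f \in P$.
Make $Q \otimes \kappa$ a bundle by declaring a function $q$ integral at $v$ if
$m \mapsto q(h_D m)$ has coefficients in $\calO_v$. Since
$f_\Gamma(h_D m) = f(\Gamma_D m)$, the map $f \mapsto f_\Gamma$ is a morphism from the
trivial bundle $P \otimes \kappa$ to $Q \otimes \kappa$.

On each composition factor of $Q$, the group $\bH$ acts through $\GL_n$. The action of
the torus of substitutions $x_i \mapsto [a_i]x_i$ extends to all values of the $a_i$,
including zero. So its weights are nonnegative, and the composition factors are
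polynomial representations. The linear part of $h_D$ carries the standard lattice to
the lattice of $T_K$ at $v$, so the bundle attached to linear functions of a tangent
vector is $\Omega$. Thus $Q \otimes \kappa$ is filtered by bundles associated to
$\Omega$ by polynomial representations. By Lemma~\ref{lem:poly}, its slopes are
nonpositive.

The quotient of $P \otimes \kappa$ by the kernel of $f \mapsto f_\Gamma$ therefore has
nonpositive degree. Normalize the Pl\"ucker coordinates of this quotient so that one
of them is $1$. Its degree is then the weighted sum, over all places, of the largest
pole order of a coordinate. So the coordinates have no poles, and lie in $\kappa_0$.
The kernel consists of the elements of $P \otimes \kappa$ which vanish on
$\Gamma \bH$, so the claim follows.

Now take $\tau \in G(\kappa_0)$, and put $g = \rho(\tau)$. By the claim, the orbits of
$\Gamma$ and $\tau(\Gamma)$ have the same closure, so they coincide. By
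\eqref{eq:galois}, there is an invertible pair $(\gamma, H)$ of level $N$ which fixes
$\Gamma$ and has $H(0) = g^{-1}$.

We next remove the linear part of $\gamma$ and pass to the limit. Let $\Sigma_N$ be the
algebraic group of invertible pairs of level $N$ which fix $\Gamma$ and for which
$H(0)$ is a power of $g$ modulo $p^N$. The images of the $\Sigma_N$ in $\GL_n(\kappa)$
are closed and decreasing, so they stabilize at a group with, say, $e$ components. For
large $N$, the identity component of $\Sigma_N$ maps onto the identity component of
that group, and its elements have $H(0) = 1$. Hence $\Sigma_N$ contains elements with
trivial image in $\GL_n(\kappa)$ and with $H(0) = g^{-e}$. These elements form a coset
of a closed subgroup. The images of these cosets at any fixed level are closed, so
they stabilize, and the inverse limit is nonempty. After replacing $e$ by a multiple,
we have a pair over $R$ which satisfies the hypotheses of Lemma~\ref{lem:upper}, with
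$H(0)^{-1} = g^e$.

The structure constants of the bracket in the frame lie in $W(\FF_{p^s})[1/p]$, so
they are fixed by $\tau$. Thus $g$, viewed as a linear map of $E_y$, is an automorphism
of Lie algebras. It also commutes with $\varphi^s$. Every derivation of $E_y$ is inner,
so $\log g^e = \operatorname{ad}(\xi)$ for a unique $\xi \in E_y$, and
$\varphi^s \xi = \xi$. The map $\operatorname{ad}$ embeds $E$ in $\End(E)$ as a direct
summand of $R[1/p]$-modules. By Lemma~\ref{lem:upper}, the horizontal section $\bw$
through $\xi$ satisfies $|\bw|_m = O(m)$.

If $\xi$ had a nonzero component in some irreducible summand of $E$, then
Lemma~\ref{lem:lower} would give $|\bw|_m \geq c\, m^{-\lambda_0}$ with
$-\lambda_0 > 1$. Hence $\xi = 0$, and $g$ has finite order. Since
$\GL_r(W(\FF_{p^s}))$ has a torsion-free subgroup of finite index, its torsion subgroup
$\rho(G(\kappa_0))$ is finite.
\end{proof}

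\section{Hyperbolicity}

In this section $k$ is finite, $X$ is projective, and $\ell \neq p$ is a prime. Let
$\calL$ be a geometrically semisimple lisse $\overline{\QQ}_\ell$-sheaf on $X^\circ$.
The identity component of its geometric monodromy group is semisimple
\cite[1.3.9]{Del}. The Lie algebra of this group is a semisimple lisse sheaf $\frg$ on
$X^\circ$, the \emph{adjoint sheaf}. A \emph{slope} of a sheaf at a closed point $z$ is
a number $\nu(\beta)/\nu(\# k(z))$, where $\beta$ is an algebraic eigenvalue of
geometric Frobenius at $z$ and $\nu$ is a $p$-adic valuation of $\overline{\QQ}$.

To pass to $F$-isocrystals, we use the following facts about companions. Consider an
irreducible lisse sheaf with determinant of finite order on a smooth variety over $k$.
Its Frobenius eigenvalues are algebraic. For each embedding of $\overline{\QQ}$ in
$\overline{\QQ}_p$, there is an irreducible overconvergent $F$-isocrystal, with
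coefficients in a finite extension of $\QQ_p$, having the same characteristic
polynomials of Frobenius (Abe \cite{Abe} for curves, Kedlaya \cite{Ked3} in general).
This companion is docile if the sheaf has unipotent local monodromy on every curve
\cite{Ked3}. If the monodromy group of the sheaf is connected, the companion has the
same monodromy group and the same tautological representation, after extension of
scalars \cite{DA1}.

\begin{theorem} \label{thm:main}
Let $X$ be a smooth projective geometrically connected variety over a finite field,
and $\Delta$ a simple normal crossings divisor. Let $\calL$ be a geometrically
semisimple lisse $\overline{\QQ}_\ell$-sheaf on $X \setminus \Delta$ which is big and is
tame along $\Delta$. Suppose that every irreducible summand of the adjoint sheaf has a
slope less than $-1$ at some closed point. Then:
\begin{enumerate}
\item[(a)] some tensor power of $\Omega^1_{X_{\kbar}}(\log \Delta)$ has a big invertible
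subsheaf;
\item[(b)] $K_X + \Delta$ is big.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:cp}, it suffices to prove (a). Suppose it fails. The classes of
the invertible subsheaves of the tensor powers of $\Omega$ form a semigroup, so the
convex cone they generate misses the open cone of big classes. Choose a nonzero linear
form $\alpha$ which is nonpositive on the first cone and nonnegative on the second.
Then $\alpha$ is a weight. Taking determinants, we see that every subspace of $\Omega$
defined over $K$ has nonpositive degree. So $T_K$ has no quotient of negative degree
defined over $K$. By Lemma~\ref{lem:gap}(b), the Harder--Narasimhan filtration of
$\Omega$ is defined over $K$, and hence $\mu_{\max}(\Omega) \leq 0$.

We will show that $G(\kappa_0)$ has finite image on $\frg$. The adjoint representation
of the geometric monodromy group has finite kernel, and $\kappa_0 \neq \kappa$, so this
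will contradict the bigness of $\calL$.

Pass to a finite Galois cover of $X^\circ$, cut out by the monodromy of $\frg$, on which
a lattice in $\frg$ is trivial modulo $\ell^2$ and the arithmetic monodromy group of
$\frg$ is connected. Replace $k$ by its field of constants. Replace $X$ by its
normalization in the cover, and remove from the boundary a closed subset of codimension
at least $2$ in $X$, so that $X$ and its boundary become smooth. We no longer need $X$
to be projective. The weight pulls back to a weight with the same field $\kappa_0$. As
the cover is tame, $\Omega$ pulls back to $\Omega$, so we still have
$\mu_{\max}(\Omega) \leq 0$. The group $G(\kappa_0)$ is replaced by a subgroup of finite
index.

Now $\frg$ is a sum of lisse simple ideals, with unipotent local monodromy on every
curve. The ideals coming from one irreducible summand are permuted transitively by the
Galois group of the cover, so each has a slope less than $-1$ somewhere. Fix one ideal
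$\frg_1$, and let $E$ be a companion realizing such a slope. Then $E$ is docile. It is
the adjoint representation of its simple monodromy group, so it has a Lie bracket,
after enlarging the coefficient field. Now forget the coefficients. The isotypic
components of the socle of $E$ are stable under the coefficient field, so $E$ is a sum
of copies of one irreducible $F$-isocrystal. By semicontinuity, it has a generic slope
less than $-1$. Theorem~\ref{thm:rho} shows that $\rho(G(\kappa_0))$ is finite.

It remains to transfer this to $\frg_1$. Choose a finite extension of $K\kappa_0$ on
which $\rho$ is trivial, and spread out a smooth model of it over $\kappa_0$. After
enlarging $k$, we may assume $\FF_{p^s} \subseteq k$, and we obtain smooth geometrically
connected $k$-varieties $Z$ and $B$ with the following properties. There is a dominant
map from $Z$ to the locus in $X^\circ$ where the Newton polygon is generic. There is a
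smooth surjection $Z \to B$ with geometrically connected fibres, whose geometric generic
fibre $Y$ is our model. The representation $\rho$ is trivial on $\pi_1(Y)$. The sequence
\[
\pi_1(Y) \to \pi_1(Z_{\kbar}) \to \pi_1(B_{\kbar}) \to 1
\]
is exact \cite[Lemma~2]{KL}, so $\rho$ is trivial on every geometric fibre.

On each closed fibre, the graded pieces of the slope filtration of $E$ are therefore
pulled back from the base point. Hence the characteristic polynomial of Frobenius at a
point of $Z$ over a finite field depends only on its image in $B$. The two pullbacks of
$\frg_1$ to $Z \times_B Z$ then have the same character, by Chebotarev's theorem.
Restricting to a copy of $Y$ with one coordinate fixed, we find that $\pi_1(Y)$ acts
unipotently on $\frg_1$. Its image is normal in the image of $\pi_1(Z_{\kbar})$, which is
Zariski dense in a simple group, so it is trivial. Thus $G(\kappa_0)$ has finite image
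on each $\frg_1$, as required.
\end{proof}

\begin{cor}
Let $f \colon \mathcal{Y} \to X \setminus \Delta$ be a smooth projective morphism. Let
$\calL$ be a tame and big direct summand of $R^w f_* \overline{\QQ}_\ell$, with a perfect
$(-1)^w$-symmetric pairing into $\overline{\QQ}_\ell(-w)$. Let $\lambda_1 \leq \lambda_2$
be the two least slopes of $\calL$ at some closed point, for some $p$-adic valuation.
Suppose that either
\begin{enumerate}
\item[(a)] $w$ is odd, the geometric monodromy group is the full symplectic group, and
$2\lambda_1 < w-1$; or
\item[(b)] $w$ is even, $\calL$ has rank at least $5$, the geometric monodromy group
contains the special orthogonal group, and $\lambda_1 + \lambda_2 < w-1$.
\end{enumerate}
Then $X \setminus \Delta$ is of log general type.
\end{cor}
\begin{proof}
The adjoint sheaf is $(\Sym^2 \calL)(w)$ in case (a) and $(\wedge^2 \calL)(w)$ in case
(b). It is irreducible and has a slope less than $-1$.
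\end{proof}

Tameness cannot be dropped from Theorem~\ref{thm:main}. For $p \geq 7$, the Kloosterman
sheaf of rank $3$ on $\mathbb{G}_m$ has geometric monodromy group $\mathrm{SL}_3$
\cite{Katz2} and slopes $0,1,2$ \cite{Spe}, while $\mathbb{G}_m$ is not of log general
type.

The condition on slopes was used only in the last paragraph of the proof of
Theorem~\ref{thm:rho}. That argument cannot reach slope $-1$, because the Serre--Tate
deformation space of an ordinary elliptic curve has the symmetries $q \mapsto q^a$ for
$a \in \ZZ_p^\times$. We expect Theorem~\ref{thm:main} to hold without the condition, but
have not proved this.

\end{document}
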